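# Homomorphisms to Odd Cycles from Graphs of Bounded Diameter

Claude

*Autonomous unpublished manuscript*

**Abstract.** For fixed $k$, the $C_{2k+1}$-Coloring problem asks whether a given graph has a homomorphism to the cycle of length $2k+1$. For $k\ge 2$, Piecyk proved that it is polynomial-time solvable on graphs of diameter $k+1$ and NP-hard on graphs of diameter $2k+2$, leaving the $k$ diameters in between open. We carry the topological approach to homomorphism reconfiguration over to this decision problem. We obtain a polynomial-time algorithm for diameter at most $2k-1$ and an $n^{O(\log n)}$-time algorithm for diameter $2k$, both in the presence of lists. Hence the problem becomes NP-hard at diameter $2k+1$ or $2k+2$, unless all of NP is solvable in quasi-polynomial time.

## 1 Introduction

A homomorphism from a graph $G$ to a graph $H$ is a map $V(G)\to V(H)$ that sends edges to edges. For a fixed loopless graph $H$, the problem *$H$-Coloring* asks whether a given graph admits such a map. In *List $H$-Coloring*, each vertex also comes with a list of permitted images. By the theorem of Hell and Nešetřil [8], $H$-Coloring is NP-complete whenever $H$ is not bipartite. The odd cycles are thus the minimal hard targets, and it is natural to ask which restrictions on the input make them tractable.

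A much studied restriction is to bound the diameter. This does not give a hereditary class, so many of the usual recursive techniques are unavailable. For the triangle, that is, for 3-Coloring, Mertzios and Spirakis [12] proved NP-completeness at diameter 3. Piecyk [14] took up the longer odd cycles. For $k\ge2$, she showed that List $C_{2k+1}$-Coloring is polynomial-time solvable at diameter $k+1$ and that $C_{2k+1}$-Coloring is NP-hard at diameter $2k+2$. These bounds differ by a factor of about two, and she left open where between them the problem becomes hard. We show that the hardness bound is nearly the right one.

**Theorem 1.** *For every fixed $k$, List $C_{2k+1}$-Coloring admits a polynomial-time algorithm on graphs of diameter at most $2k-1$.*

At the next diameter the argument for Theorem 1 breaks down, and most of the paper is devoted to this case.

**Theorem 2.** *For every fixed $k$, List $C_{2k+1}$-Coloring can be solved in time $n^{O(\log n)}$ on $n$-vertex graphs of diameter at most $2k$.*

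The table compares these results with those of [14] for $k\ge2$.

| Diameter | Piecyk [14] | This paper |
|---|---|---|
| at most $k+1$ | polynomial | polynomial |
| $k+2,\dots,2k-1$ | subexponential for $k+2$, otherwise open | polynomial |
| $2k$ | subexponential for $k=2$, otherwise open | quasi-polynomial |
| $2k+1$ | subexponential for $k=2$, otherwise open | not settled |
| at least $2k+2$ | NP-hard | |

The classification is not complete. We do not decide whether diameter $2k+1$ is NP-hard for $k\ge2$, and at diameter $2k$ our running time is not polynomial. The constant in the exponent of Theorem 2 also grows very quickly with $k$.

### 1.1 Our results and their relation to the topological approach

Wrochna [15] compares two homomorphisms to a square-free graph through the classes of their images of walks in the fundamental groupoid. Lévêque, Mühlenthaler and Suzan [10] extended this method to digraphs. Its central observation is that the behavior of one vertex determines that of all the others, by transport along walks of $G$. One then classifies the behaviors that are compatible with all closed walks and checks the remaining local conditions.

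We use the same scheme for a problem in which no homomorphism is given. If the target is $C_{2k+1}$ and a walk has length at most $2k$, then the class of its image depends only on the colors of its ends. So in a graph of diameter $2k$, precoloring a single vertex ties the colors of all other vertices to the winding numbers of closed walks. Below diameter $2k$, this leaves so little freedom that arc consistency reduces the problem to 2-SAT.

For diameter $2k$, we branch on partial colorings of constant size whenever this decreases a certain potential by a constant factor. One ingredient of the potential is the dimension of a space of formal homotopy classes. When no such branching is possible, either this space is trivial or some nonzero class is compatible with every precoloring of a large sample of vertices. We classify the second situation: either the instance reduces to 2-SAT, or the target splits into an odd number $q\ge3$ of equal *sectors*. In the latter case we transport a binary choice along a chain of shortest paths and obtain a decrease of the potential after all.

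Sectors arise from natural examples. If $2k+1=3\lambda$, take a graph of diameter 2 and replace each edge by a path of length $\lambda$. The result has diameter at most $2k$, and each 3-coloring of the original graph gives a homomorphism to $C_{2k+1}$ that sends the original vertices to the centers of three sectors.

### 1.2 Related work

The closest work is [14]. Besides the results above, it shows that List $H$-Coloring is polynomial-time solvable at diameter 2 if $H$ is triangle-free. For 3-Coloring at diameter 2, subexponential algorithms are due to Mertzios and Spirakis [12] and to Dębski, Piecyk and Rzążewski [3], and polynomial-time algorithms under forbidden cycles are given in [9, 11, 13]. Our concern is $k\ge2$, but the proofs do not need this assumption. For $k=1$, Theorem 2 gives the quasi-polynomial bound asked for in [7, Problem 1].

Several of our tools are borrowed. Winding numbers of colorings appear in the work of Cereceda, van den Heuvel and Johnson [2] on 3-recoloring. Guessing one vertex of each color is taken from [14], and finishing with 2-SAT goes back to Edwards [4]. The systems of Section 5.1 are the usual local consistency families [6], and our weightings are solutions of a linear relaxation without sign constraints, as in [1]. Branchings in which only one child makes substantial progress were used by Feder and Hell [5], and random samples of precolored vertices were used in [3].

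### 1.3 Organization

Section 2 fixes notation. Section 3 contains two reductions that are used by both algorithms. Theorem 1 is proved in Section 4 and Theorem 2 in Section 5.

## 2 Preliminaries

Graphs are finite and simple, and the input graph $G$ is connected and has $n$ vertices. We fix $k\ge1$, put $p=2k+1$, and let $C$ be the cycle on $\mathbb Z_p$ in which $a$ is adjacent to $a\pm1$. The vertices of $C$ are *colors*. A *coloring* of an instance $(G,L)$ is a homomorphism $\phi\colon G\to C$ with $\phi(v)\in L(v)$ for all $v$. A *partial coloring* is a coloring of an induced subgraph. For adjacent colors, $\operatorname{sgn}(a,b)\in\{1,-1\}$ is defined by $b=a+\operatorname{sgn}(a,b)$.

**Displacement.** Let $W$ be a walk from $u$ to $v$, and let $\phi$ be a partial coloring defined on its vertices. The *displacement* $\delta_\phi(W)$ is the sum of $\operatorname{sgn}(\phi(x),\phi(x'))$ over the oriented edges $(x,x')$ of $W$. It is the difference between the ends of a lift of $\phi(W)$ to the universal cover $\mathbb Z$ of $C$. Together with $\phi(u)$, it determines the class of $\phi(W)$ in the fundamental groupoid. Clearly
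$$|\delta_\phi(W)|\le|W|,\qquad \delta_\phi(W)\equiv|W|\pmod 2,\qquad \delta_\phi(W)\equiv\phi(v)-\phi(u)\pmod p .$$

A walk is *short* if its length is at most $2k$. For $j\in\mathbb Z_p$, let $D_0(j)$ be the unique even integer in $[-2k,2k]$ congruent to $j$. For $j\neq0$, let $D_1(j)$ be the unique odd one. We write $D_W$ for $D_0$ or $D_1$ according to the parity of $|W|$. The three relations above immediately give the following.

**Lemma 3.** *Let $W$ be a short walk from $u$ to $v$, colored by $\phi$.*

1. *If $|W|$ is odd, then $\phi(u)\ne\phi(v)$.*
2. *We have $\delta_\phi(W)=D_W(\phi(v)-\phi(u))$.*
3. *If $|W|$ is even and $\phi(v)=\phi(u)-\eta$ with $\eta=\pm1$, then $|W|=2k$, and the vertex reached after $i$ steps has color $\phi(u)+\eta i$.*

**Half-cycles.** A *half-cycle* is a set $I_a=\{a,a+2,\dots,a+2k\}\subseteq\mathbb Z_p$. The only edge of $C$ inside $I_a$ joins its two *ends* $a$ and $a+2k=a-1$. Deleting this edge from $C$ leaves a path with bipartition classes $I_a$ and $\mathbb Z_p\setminus I_a\subseteq I_{a+1}$.

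## 3 General tools

Both algorithms shrink the lists until the following lemma applies.

**Lemma 4.** *If every list is contained in a half-cycle, then we can decide in polynomial time whether $(G,L)$ has a coloring.*

*Proof.* Choose $a_v$ with $L(v)\subseteq I_{a_v}$, and write the color of $v$ as $a_v+2i_v$ with $0\le i_v\le k$. An edge $uv$ requires $2(i_u-i_v)\equiv a_v-a_u\pm1 \pmod p$, so $i_u-i_v$ must lie in one of two consecutive residue classes. Since $i_u-i_v\in[-k,k]$, the requirement is either $c\le i_u-i_v\le c+1$ for some integer $c$, or $(i_u,i_v)\in\{(0,k),(k,0)\}$.

Introduce Boolean variables $[i_v\ge t]$, which are constants for $t\le0$ and for $t>k$, and add the clauses $[i_v\ge t+1]\Rightarrow[i_v\ge t]$. A value $t$ is excluded by the clause $[i_v\ge t]\Rightarrow[i_v\ge t+1]$. An inequality $i_u-i_v\ge c$ is expressed by the clauses $[i_v\ge t]\Rightarrow[i_u\ge t+c]$ for $0\le t\le k$. For a requirement of the second kind, we exclude the values $1,\dots,k-1$ and demand that exactly one of $[i_u\ge1]$ and $[i_v\ge1]$ holds. This is an instance of 2-SAT. ∎

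An instance is *anchored* if it has distinct vertices $r_a$, $a\in\mathbb Z_p$, such that $L(r_a)\subseteq\{a\}$ and $r_ar_{a+1}\in E(G)$ for all $a$.

**Lemma 5.** *It suffices to prove Theorems 1 and 2 for anchored instances.*

*Proof.* A coloring that misses a color $a$ does not use the edge $\{a-1,a\}$. So $G$ is bipartite, and its two sides are mapped to $I_a$ and $\mathbb Z_p\setminus I_a$ in one of two ways. Such colorings can be found with $2p$ applications of Lemma 4.

To find a surjective coloring, we try all of the at most $n^p$ choices of vertices $r_a$, intersect $L(r_a)$ with $\{a\}$, and add the edges $r_ar_{a+1}$. This does not increase the diameter. ∎

## 4 Diameter at most $2k-1$

The lists are *arc consistent* if, for every edge $uv$, each color in $L(v)$ has a neighbor in $L(u)$. Repeatedly deleting colors that violate this condition takes polynomial time and preserves all colorings.

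**Lemma 6.** *Let $(G,L)$ be an anchored instance of diameter at most $2k-1$ with nonempty, arc consistent lists. Then every list is contained in a half-cycle.*

*Proof.* We first show that no list contains two adjacent colors. Suppose that $a,a+1\in L(v)$, and let $W$ be a shortest path from $r_a$ to $v$. By arc consistency, $C$ has walks of length $|W|$ from $a$ to $a$ and from $a$ to $a+1$. By Lemma 3, the first walk shows that $|W|$ is even, and the second then shows that $|W|=2k$. This is a contradiction.

We now use induction on the distance from $r_0$, whose list is a singleton. Let $uv$ be an edge such that $L(u)$ is contained in a half-cycle. The ends of this half-cycle are adjacent, so $L(u)$ misses one of them. Hence $L(u)\subseteq\{b,b+2,\dots,b+2k-2\}$ for some $b$, and arc consistency gives $L(v)\subseteq I_{b-1}$. ∎

*Proof of Theorem 1.* Given an anchored instance, we make the lists arc consistent. If a list becomes empty, we reject. Otherwise Lemmas 6 and 4 apply. ∎

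## 5 Diameter $2k$

In this section, $(G,L)$ is an anchored instance of diameter at most $2k$, so every shortest path is short. We use the constants
$$w=4p\,2^p,\qquad \varepsilon=\frac1{8p^{w+1}} .$$

### 5.1 Systems and their potential

A *system* is a family $\mathcal F$ of partial colorings, called its *members*, with three properties:

- every member has at most $w$ vertices in its domain;
- every restriction of a member is a member;
- every member with fewer than $w$ vertices extends, within $\mathcal F$, to any further vertex.

We use the last property without comment, in particular to extend a member to a short walk. A union of systems is a system. So every family of partial colorings on at most $w$ vertices contains a largest system, possibly empty, and we can compute it in polynomial time by deleting offending members.

A coloring *belongs* to $\mathcal F$ if all its restrictions to at most $w$ vertices are members. For $\sigma\in\mathcal F$, let $\mathcal F[\sigma]$ be the largest system consisting of members of $\mathcal F$ that agree with $\sigma$ wherever both are defined. Let $\mathcal F-\sigma$ be the largest system contained in $\mathcal F\setminus\{\sigma\}$. The small restrictions of a coloring form a system. Hence a coloring that belongs to $\mathcal F$ also belongs to $\mathcal F[\sigma]$ or to $\mathcal F-\sigma$.

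The *viable set* $S(x)$ of a vertex $x$ is the set of colors that members give to $x$. For an oriented edge $e=(x,x')$, let $P(e)$ be the set of pairs $(\sigma(x),\sigma(x'))$ given by members $\sigma$. We attach three kinds of numbers to a nonempty system.

**Copies.** For nonempty $S\subseteq\mathbb Z_p$, a *copy* of $S$ is a vertex $z$ with $S(z)\supseteq S$. Let $n_S$ be the number of copies of $S$.

**Formal homotopy classes.** A *weighting* $\nu$ assigns a rational number $\nu_e(a,b)$, possibly negative, to each oriented edge $e=(x,x')$ and each pair of adjacent colors. We require that

- $\nu_e(a,b)=0$ unless $(a,b)\in P(e)$;
- $\nu_{(x,x')}(a,b)=\nu_{(x',x)}(b,a)$;
- $\mu_x(a):=\sum_b\nu_{(x,x')}(a,b)$ does not depend on the neighbor $x'$ of $x$.

Since $G$ is connected, the *mass* $\sum_a\mu_x(a)$ is the same for all $x$. Put
$$\nu(e)=\sum_{(a,b)}\operatorname{sgn}(a,b)\,\nu_e(a,b),$$
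and let $\nu(W)$ be the sum of $\nu(e)$ along a walk $W$. A coloring $\phi$ that belongs to $\mathcal F$ gives a weighting of mass one with $\nu(W)=\delta_\phi(W)$.

Two antisymmetric functions on oriented edges are in the same *class* if their difference has the form $(x,x')\mapsto g(x')-g(x)$. Equivalently, they have the same sum along every closed walk. Let $\mathcal H(\mathcal F)$ be the vector space of classes of the functions $e\mapsto\nu(e)$, where $\nu$ ranges over the weightings of mass zero.

**Binary choices.** Let $h$ be a color, let $\lambda<p$ be a positive divisor of $p$, and put $q=p/\lambda$. Define $s\colon\mathbb Z_p\to\mathbb Z_q$ by $s(h+i\lambda+j)=i$ for $|j|\le(\lambda-1)/2$. Let $Q_{h,\lambda}$ be the set of vertices $x$ such that $S(x)$ contains $h+\lambda$ or $h-\lambda$, and $x$ is joined to $r_h$ by a walk of odd length less than $2\lambda$.

Two vertices $x,x'$ are *equivalent* if $s(\sigma(x))=s(\sigma(x'))$ for all members $\sigma$ defined on both. This relation is transitive because members extend to a third vertex. Let $b_{h,\lambda}$ be the number of equivalence classes that meet $Q_{h,\lambda}$.

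**The potential.** If $\mathcal F$ is empty or has no weighting of mass one, put $\Phi(\mathcal F)=0$. Otherwise put
$$\Phi(\mathcal F)=\bigl(1+\dim\mathcal H(\mathcal F)\bigr)\prod_S(1+n_S)\prod_{h,\lambda}(1+b_{h,\lambda}).$$
This is an integer of size $n^{O(1)}$, computable in polynomial time, and it is positive if some coloring belongs to $\mathcal F$. In a nonempty subsystem, viable sets and $Q_{h,\lambda}$ can only shrink, every weighting is also a weighting of $\mathcal F$, and equivalence can only become coarser. So passing to a subsystem increases neither $\Phi$ nor any of its factors.

We call $\mathcal F$ *stable* if $\Phi(\mathcal F)>0$ and $\Phi(\mathcal F[\sigma])>(1-\varepsilon)\Phi(\mathcal F)$ for all $\sigma\in\mathcal F$. The following analogue of Lemma 6 is the main step towards Theorem 2.

**Theorem 7.** *In a stable system, every viable set is contained in a half-cycle.*

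We fix a stable system $\mathcal F$ until the end of the proof of Theorem 7.

### 5.2 Independent copies

Let $t\ge1$ be one of the numbers $\dim\mathcal H$, $n_S$, $b_{h,\lambda}$ for $\mathcal F$, and let $t'$ be its value for $\mathcal F[\sigma]$. Since no factor of $\Phi$ increases, stability gives $1+t'>(1-\varepsilon)(1+t)$. Therefore
$$t-t'<2\varepsilon t. \tag{1}$$

A copy $z$ of $S$ is *free* over a vertex set $Y$ if, for every member $\sigma$ with domain $Y$ and every $c\in S$, the map $\sigma\cup\{z\mapsto c\}$ is well defined and is a member.

**Lemma 8.** *If $|Y|<w$ and $n_S\ge1$, then all but at most a fraction $2\varepsilon p^w$ of the copies of $S$ are free over $Y$.*

*Proof.* There are at most $p^w$ members $\sigma$ with domain $Y$. By (1), for each of them, less than a fraction $2\varepsilon$ of the copies of $S$ cease to be copies in $\mathcal F[\sigma]$. Let $z$ remain a copy for every $\sigma$. For $c\in S$, the member $z\mapsto c$ of $\mathcal F[\sigma]$ extends to $Y$, and the extension agrees with $\sigma$. So $z$ is free. ∎

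Let $S_1,\dots,S_m$, with $m\le w$, be sets that have copies. Applying Lemma 8 repeatedly gives copies $z_1,\dots,z_m$ that are *independent*: every choice of colors $c_i\in S_i$ defines a member $z_i\mapsto c_i$. We regard the $z_i$ as an indexed family, since copies of singletons may coincide. Independent copies of the same set can receive the same color, so by Lemma 3 they are at even distance.

### 5.3 Classes compatible with every precoloring

We begin with the linear form of the transport along short walks.

**Lemma 9.** *Let $\nu$ be a weighting of a system in which $S(z)=\{c\}$. For every short walk $W$ from $z$ to $x$,*
$$\nu(W)=\sum_{a\in S(x)}D_W(a-c)\,\mu_x(a).$$

*Proof.* The statement is clear for the empty walk. Let $W'$ be a short walk obtained from $W$ by appending $e=(x,x')$. Each $(a,b)\in P(e)$ extends to a coloring of $W'$, in which $z$ has color $c$. By Lemma 3,
$$D_{W'}(b-c)=D_W(a-c)+\operatorname{sgn}(a,b).$$
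Multiplying by $\nu_e(a,b)$ and summing gives the induction step. ∎

**Lemma 10.** *If $\mathcal H(\mathcal F)=0$, then every viable set is contained in a half-cycle.*

*Proof.* Let $S$ be a viable set, and take independent copies $z_1,z_2,z_3$ of $S$. Let $T$ be a closed walk formed by three shortest paths between them. These paths have even length.

For $c_1,c_2,c_3\in S$, let $\sigma$ be the member $z_i\mapsto c_i$. By stability, $\mathcal F[\sigma]$ has a weighting $\nu$ of mass one, and Lemma 9 gives
$$\nu(T)=D_0(c_2-c_1)+D_0(c_3-c_2)-D_0(c_3-c_1).$$
Any two of these weightings differ by a weighting of $\mathcal F$ of mass zero. Since $\mathcal H(\mathcal F)=0$, the value $\nu(T)$ does not depend on $\sigma$. Taking $c_1=c_2=c_3$ shows that it is zero.

Hence, for fixed $c_1$, the even integers $D_0(c-c_1)$ with $c\in S$ differ pairwise by at most $2k$. If $t$ is the least of them, then $S\subseteq I_{c_1+t}$. ∎

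For $f\colon\mathbb Z_p\to\{0,1\}$, let $K(f)$ be the set of edges $ab$ of $C$ with $f(a)=f(b)$. This set is nonempty because $p$ is odd.

**Lemma 11.** *If $\mathcal H(\mathcal F)\ne0$, then there is a function $f\colon\mathbb Z_p\to\{0,1\}$ such that*

1. *$f$ is constant on every viable set, and*
2. *some viable set contains all ends of the edges in $K(f)$.*

*Proof.* Choose an independent family $Z$ consisting of $4p$ copies of each set that occurs as a viable set. It has fewer than $w$ elements. For the rest of the proof, "copy" refers to these chosen copies. Let $\Omega$ be the set of members with domain $Z$ that give each copy of $S$ a color from $S$.

By (1), the subspaces $\mathcal H(\mathcal F[\sigma])$ with $\sigma\in\Omega$ have codimension less than $2\varepsilon\dim\mathcal H(\mathcal F)$. As $2\varepsilon|\Omega|<1$, they have a nonzero class in common. Let $\alpha$ be an edge function representing it. For each $\sigma\in\Omega$, choose a weighting $\nu^\sigma$ of $\mathcal F[\sigma]$ of mass zero in this class, with marginals $\mu^\sigma$. There is then a function $g_\sigma$ with $g_\sigma(r_0)=0$ such that
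$$\nu^\sigma(W)=\alpha(W)+g_\sigma(v)-g_\sigma(u)$$
for every walk $W$ from $u$ to $v$.

Fix a shortest path $W_{uv}$ from $u$ to $v$ for all $u,v$. For $z\in Z$ and any vertex $x$, put
$$\ell(z,x)=\alpha(W_{r_0z})+\alpha(W_{zx}).$$
In $\mathcal F[\sigma]$, each of $r_0$ and $z$ has just one viable color. Since the mass is zero, $\mu_z^\sigma=0$. Applying Lemma 9 to both paths gives
$$\ell(z,x)+g_\sigma(x)=\sum_a D_{W_{zx}}(a-\sigma(z))\,\mu^\sigma_x(a), \tag{2}$$
where $a$ ranges over the colors viable for $x$ in $\mathcal F[\sigma]$.

**Claim 1.** *If $z,z'$ are copies of the same set and their distances from $x$ have the same parity, then $\ell(z,x)=\ell(z',x)$. Moreover, fewer than $p$ copies of $S(x)$ are at odd distance from $x$.*

*Proof of the claim.* For the first statement, use (2) with $\sigma(z)=\sigma(z')$. If the second statement failed, then some $\sigma\in\Omega$ would use every color of $S(x)$ on a copy at odd distance from $x$. By Lemma 3, the vertex $x$ would have no viable color in the nonempty system $\mathcal F[\sigma]$, which is impossible. ◇

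Let $m(x)$ be the common value of $\ell(z,x)$ over the copies $z$ of $S(x)$ at even distance from $x$. Since the class of $\alpha$ is nonzero, there is an oriented edge $e=(x,x')$ with
$$\omega:=m(x)+\alpha(e)-m(x')\neq0 .$$

We fix this edge and choose a suitable $\sigma$. For each viable set $S$, select $2p$ copies whose distances from $x$ have the same parity, and $2p$ copies whose distances from $x'$ have the same parity. By Claim 1, the first parity is even if $S=S(x)$, and the second is even if $S=S(x')$. Each selection has at least $2|S|$ elements. So some $\sigma\in\Omega$ uses every color of $S$ in both selections, simultaneously for all $S$.

Write $\nu=\nu_e^\sigma$. For each color $c$, define
$$F(c)=\sum_{(a,b)}\nu(a,b)\,D_0(a-c),\qquad F'(c)=\sum_{(a,b)}\nu(a,b)\bigl(D_0(b-c)-\operatorname{sgn}(a,b)\bigr).$$

**Claim 2.** *The following hold.*

*(i) There are numbers $A\ne A'$ such that $F=A$ on $S(x)$ and $F'=A'$ on $S(x')$.*

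*(ii) On each viable set, $F$ or $F'$ is constant.*

*(iii) For adjacent colors $c,d$, we have $F(c)-F'(d)=\pm2p\,\nu(d,c)$.*

*Proof of the claim.* By (2), on $S(x)$ we have $F=m(x)+g_\sigma(x)$. On $S(x')$ we have
$$F'=m(x')+g_\sigma(x')-\nu^\sigma(e)=m(x')+g_\sigma(x)-\alpha(e).$$
These two values differ by $\omega$, which proves (i).

For (ii), consider the copies of a viable set $S$ that were selected for $x$. If their distances from $x$ are even, then (2) and Claim 1 show that $F$ is constant on $S$. Suppose that they are odd. Then no $c\in S$ is viable for $x$ in $\mathcal F[\sigma]$, so $\nu(a,b)\ne0$ implies $a\ne c$. In that case $D_0(b-c)-\operatorname{sgn}(a,b)$ is an odd integer in $[-p,p]$ congruent to $a-c\neq0$, so it equals $D_1(a-c)$. Now (2) and Claim 1 show that $F'$ is constant on $S$.

For (iii), let $\eta=\operatorname{sgn}(c,d)$. The coefficient of $\nu(a,b)$ in $F(c)-F'(d)$ is
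$$D_0(a-c)+\operatorname{sgn}(a,b)-D_0(b-d).$$
It is odd, congruent to $\eta$ modulo $p$, and at most $4k+1=2p-1$ in absolute value. So it equals $\eta$ or $\eta-2p\eta$. The second value occurs exactly when all three terms are extremal with sign $-\eta$, that is, when $(a,b)=(d,c)$. As $\nu$ has total sum zero, (iii) follows. ◇

If $(c,d)\in P(e)$, then $c\in S(x)$ and $d\in S(x')$. By (i) and (iii), we get $\nu(d,c)\ne0$, and so $(d,c)\in P(e)$. Thus $P(e)$ consists of both orientations of a nonempty set $K$ of edges of $C$. In particular, $S(x)=S(x')$ is the set of ends of these edges.

Now consider an edge $cd$ of $C$.

- If $cd\notin K$, then (iii) gives $F(d)=F'(c)$ and $F'(d)=F(c)$.
- If $cd\in K$, then (i) gives $F(c)=F(d)=A$ and $F'(c)=F'(d)=A'$.

Going around $C$ from an edge of $K$, we find that $\{F(c),F'(c)\}=\{A,A'\}$ for every color $c$. It follows that $F(c)=F(d)$ if and only if $cd\in K$.

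Let $f$ be the indicator function of $F^{-1}(A)$. Then $K(f)=K$, which gives statement 2. Since $F'=A+A'-F$, statement 1 follows from (ii). ∎

### 5.4 Sectors and transport

In this subsection, $f$ is as in Lemma 11, $K=K(f)$, and we assume that $|K|\ge2$. Our aim is to contradict stability. The components of $C-K$ are called *sectors*.

**Lemma 12.** *There is a divisor $\lambda<p$ of $p$ such that $C$ has $q=p/\lambda\geq3$ sectors, each with $\lambda$ vertices. Moreover, some viable set contains the centers of all sectors.*

*Proof.* Let $K_0=\{a:\{a,a+1\}\in K\}$. Take independent copies $y,y'$ of the set of ends of the edges in $K$, and a shortest path $y=v_0,v_1,\dots$ from $y$ to $y'$. Its length is even.

Let $a,a'\in K_0$. By Lemma 3, coloring $(y,y')$ with $(a+1,a)$ shows that the path has length $2k$ and that $a+1+i\in S(v_i)$ for $0\le i\le2k$. Coloring $(y,y')$ with $(a',a'+1)$ shows that $a'-i\in S(v_i)$.

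Choose $i$ with $2i\equiv a'-a-2\pmod p$. Then $S(v_i)$ contains $a+1+i$ and $a+2+i$. Since $f$ is constant on $S(v_i)$, the set $K_0$ contains $a+1+i$, which equals $(a+a')/2$ in $\mathbb Z_p$.

So $K_0$ is closed under midpoints. A translate of $K_0$ containing $0$ is closed under halving. Being finite, it is also closed under doubling, and hence under addition. Therefore $K_0$ is a coset of a subgroup $\lambda\mathbb Z_p$, where $\lambda$ divides $p$. Its size $q$ is odd and at least 2.

Finally, the centers of the sectors are the colors $a+1+(\lambda-1)/2$ with $a\in K_0$. All of them lie in $S(v_{(\lambda-1)/2})$. ∎

Fix a center $h$. The map $s$ from Section 5.1 numbers the sectors, and we abbreviate $s(\sigma(x))$ to $s_\sigma(x)$. A vertex is *central* if its viable set contains a center.

Since $f$ is constant on viable sets, each edge of $G$ is mapped into $K$ either by all members defined on it or by none. In the first case we call it a *crossing* edge. For a member $\sigma$ defined on a short walk $W$ from $u$ to $v$, let $\chi_\sigma(W)$ be the contribution of the crossing edges to $\delta_\sigma(W)$. This is the signed number of sector boundaries between the ends of the lift of $\sigma(W)$. So
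$$\chi_\sigma(W)\equiv s_\sigma(v)-s_\sigma(u)\pmod q,$$
and the parity of $\chi_\sigma(W)$ does not depend on $\sigma$.

**Lemma 13.** *If both ends of a short walk $W$ are central, then $|\chi_\sigma(W)|\le|W|/\lambda$ for all members $\sigma$ defined on $W$.*

*Proof.* Number the edges of $W$ from $1$ to $|W|$. Some member colors $W$ so that its first vertex receives a center. Hence every crossing edge has index at least $(\lambda+1)/2$. Symmetrically, every crossing edge has index at most $|W|+1-(\lambda+1)/2$. So the indices of crossing edges differ by at most $|W|-\lambda$.

If $|\chi_\sigma(W)|=j\ge1$, then the lift of $\sigma(W)$ passes $j$ consecutive sector boundaries in the same direction. This requires two crossing edges whose indices differ by at least $(j-1)\lambda$. Thus $j\lambda\le|W|$. ∎

The next lemma reflects the sector of one vertex in the sector of another.

**Lemma 14.** *Let $x,y$ be central. Suppose that some member gives them the same sector and some member gives them consecutive sectors. Then there is a central vertex $z$ such that, for all members $\sigma$ defined on $x,y,z$ and for $\eta=\pm1$,*
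$$s_\sigma(x)=s_\sigma(y)+\eta\quad\Longrightarrow\quad s_\sigma(z)=s_\sigma(y)-\eta .$$
*If $y=r_h$, then $z\in Q_{h,\lambda}$.*

*Proof.* Let $W$ be a shortest path from $x$ to $y$. As $|W|<q\lambda$, Lemma 13 gives $|\chi_\sigma(W)|\le q-1$ for all $\sigma$. A member that gives $x$ and $y$ the same sector therefore has $\chi_\sigma(W)=0$. So $\chi_\sigma(W)$ is even for all $\sigma$. Consequently,
$$s_\sigma(x)=s_\sigma(y)+\eta\quad\Longrightarrow\quad\chi_\sigma(W)=\eta(q-1). \tag{3}$$

Take a member $\sigma_0$, defined on $W$, that satisfies the left-hand side of (3) for some sign $\eta_0$. Since $q\ge3$, the lift of $\sigma_0(W)$ traverses the whole of the sector preceding its final one. Let $z$ be a vertex of $W$ whose lift is the center of that sector, and split $W=W_1W_2$ at $z$. Then $z$ is central, $\chi_{\sigma_0}(W_1)=\eta_0(q-2)$, and $\chi_{\sigma_0}(W_2)=\eta_0$.

By Lemma 13, we have $|W_1|\ge(q-2)\lambda$ and $|W_2|\ge\lambda$. As $|W|<q\lambda$, it follows that $|W_1|<(q-1)\lambda$ and $|W_2|<2\lambda$. Applying Lemma 13 again, every member $\sigma$ defined on $W$ satisfies
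$$|\chi_\sigma(W_1)|\le q-2,\qquad|\chi_\sigma(W_2)|\le1.$$
So $\chi_\sigma(W)=\eta(q-1)$ forces $\chi_\sigma(W_2)=\eta$. Together with (3), this proves the implication.

If $y=r_h$, then $\sigma_0(z)=h-\eta_0\lambda$ and $\delta_{\sigma_0}(W_2)=\eta_0\lambda$. So $|W_2|$ is odd, and $z\in Q_{h,\lambda}$. ∎

**Lemma 15.** *Under the assumptions of this subsection, there is a member $\tau$ such that the value of $b_{h,\lambda}$ for $\mathcal F[\tau]$ is at most three quarters of its value for $\mathcal F$, which is positive.*

*Proof.* Write $Q=Q_{h,\lambda}$ and $b=b_{h,\lambda}$. We have $b\ge1$, because $r_{h+\lambda}\in Q$.

Let $x\in Q$, and let $W$ be a walk of odd length less than $2\lambda$ from $r_h$ to $x$. This walk is short. A member that colors $x$ with $h\pm\lambda$ gives it displacement $\pm\lambda$, so $\chi_\sigma(W)$ is always odd. By Lemma 13, we conclude that $s_\sigma(x)=\pm1$ for all members $\sigma$ defined on $x$.

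*Choosing $\tau$.* Choose one representative in $Q$ from each of the $b$ classes. By Lemma 12, the set of all centers has copies. Pick $p$ such copies $y_1,\dots,y_p$ uniformly and independently at random. Call a representative $x$ *good* if each $y_i$ is free over $\{x,y_1,\dots,y_{i-1}\}$.

By Lemma 8, a given representative fails to be good with probability at most $2\varepsilon p^{w+1}<1/2$. So we can fix $y_1,\dots,y_p$ such that at least $b/2$ representatives are good. For a good $x$, every viable color of $x$ and every choice of centers for the $y_i$ together form a member. In particular, the map $\tau$ that colors all the $y_i$ with $h$ is a member.

*Transporting a good representative.* Let $x$ be good, and fix a viable color $c$ of $x$. Its sector is some $\eta=\pm1$. We construct central vertices $z_0=x,z_1,\dots,z_p$, where $z_i$ is obtained by applying Lemma 14 to $(z_{i-1},y_i)$.

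Suppose that $z_0,\dots,z_i$ have been constructed. For signs $\eta_1,\dots,\eta_i$, put
$$t_j=\eta+2(\eta_1+\dots+\eta_j)\in\mathbb Z_q\qquad(0\le j\le i).$$
Color $x$ with $c$, and color each $y_j$, $j\le i$, with the center of sector $t_{j-1}+\eta_j$. By Lemma 14 and induction on $j$, every extension of this member to $z_1,\dots,z_i$ puts $z_j$ in sector $t_j$. If $i<p$, we may also color $y_{i+1}$ with the center of sector $t_i$ or with that of sector $t_i+1$. So Lemma 14 applies to $(z_i,y_{i+1})$, and the construction continues.

The sum $\eta_1+\dots+\eta_p$ can be any odd integer in $[-p,p]$. Since $q$ is odd and $q\le p$, the sector $t_p$ can therefore be any element of $\mathbb Z_q$. In particular, Lemma 14 applies to $(z_p,r_h)$ and yields a vertex $z\in Q$.

*Comparing $x$ and $z$.* Choosing the signs so that $t_p=\eta$ gives a member that puts $x$ in sector $\eta$ and $z$ in sector $-\eta\ne\eta$. Hence $x$ and $z$ are not equivalent in $\mathcal F$.

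In $\mathcal F[\tau]$, on the other hand, the vertices $y_1,\dots,y_p,r_h$ are always in sector $0$, and $x$ is always in sector $1$ or $-1$. Each of the $p+1$ applications of Lemma 14 reverses the sign. As $p+1$ is even, $x$ and $z$ are equivalent in $\mathcal F[\tau]$.

So at least $b/2$ of the classes that meet $Q$ are merged, in $\mathcal F[\tau]$, with another such class. This reduces their number by at least $b/4$. ∎

### 5.5 Proof of Theorems 7 and 2

*Proof of Theorem 7.* If $\mathcal H(\mathcal F)=0$, we are done by Lemma 10. Otherwise, let $f$ be given by Lemma 11. If $|K(f)|\ge2$, then Lemma 15 contradicts (1), since $2\varepsilon<1/4$.

Hence $K(f)$ consists of a single edge $\{a-1,a\}$, and $f$ is a proper 2-coloring of the path obtained from $C$ by deleting it. The two classes of $f$ are $I_a$ and $\mathbb Z_p\setminus I_a\subseteq I_{a+1}$. Each viable set is contained in one of them. ∎

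*Proof of Theorem 2.* By Lemma 5, we may assume that the instance is anchored. We start with the largest system, to which every coloring belongs, and process a system $\mathcal F$ as follows.

1. If $\Phi(\mathcal F)=0$, discard $\mathcal F$.
2. Otherwise, if some member $\sigma$ satisfies $\Phi(\mathcal F[\sigma])\le(1-\varepsilon)\Phi(\mathcal F)$, recursively process $\mathcal F[\sigma]$ and $\mathcal F-\sigma$.
3. Otherwise $\mathcal F$ is stable. By Theorem 7, we can use Lemma 4 to decide whether $G$ has a coloring with the lists $S(x)$. If it does, accept.

We reject if no branch accepts. Since $S(x)\subseteq L(x)$, the algorithm accepts only yes-instances. Conversely, a coloring that belongs to $\mathcal F$ prevents $\mathcal F$ from being discarded, belongs to one of the two systems in step 2, and respects the lists in step 3. So the algorithm is correct.

Each call takes polynomial time, apart from its recursive calls. Both systems in step 2 are proper subsystems of $\mathcal F$, so the recursion has depth $n^{O(1)}$. The potential is an integer of size $n^{O(1)}$ that never increases along a branch, and each step from $\mathcal F$ to $\mathcal F[\sigma]$ multiplies it by at most $1-\varepsilon$. Hence each branch contains $O(\log n)$ steps of this kind. A node of the recursion tree is determined by its depth and the positions of these steps, so there are $n^{O(\log n)}$ nodes. ∎
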